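\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hypertexnames=false]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\DCAT}{\mathsf{D}}
\newcommand{\GL}{\mathrm{GL}}
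\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\cone}{cone}
\newcommand{\spref}[1]{\href{http://stacks.math.columbia.edu/tag/#1}{#1}}

\title{Locally projective morphisms and the resolution property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that an algebraic space that is proper and \'etale-locally projective over a noetherian scheme with an ample line bundle has the resolution property. This answers Totaro's question, in all dimensions and with arbitrary singularities, for families of curves, locally trivial projective fibrations and \'etale-local blow-ups over quasi-projective varieties.
\end{abstract}
\maketitle

\section{Introduction}
In \cite[Thm.~4.1 \& Thm.~E]{HR18}, Hall and Rydh showed that quasi-compact and quasi-separated stacks with quasi-finite diagonal admit finite flat presentations by affine schemes Nisnevich-locally, and deduced an induction principle. Such principles produce enough perfect complexes from local data \cite{HR17,HR18}. They do not produce vector bundles, which seldom extend across closed subsets. We will prove a local-to-global theorem for vector bundles.

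A noetherian algebraic space has the \emph{resolution property} if each of its coherent sheaves is a quotient of a vector bundle. By \cite[Thm.~1.1]{Tot04} and \cite[Thm.~1.1]{Gro17}, this holds exactly when the space is the quotient of a quasi-affine scheme by a free action of some $\GL_n$. Totaro asked whether separated schemes and algebraic spaces have this property \cite[Question~1]{Tot04}.

Let $S$ be a scheme. A proper morphism of algebraic spaces $X\to S$ is \emph{\'etale-locally projective} if $X\times_S S'\to S'$ has a relatively ample line bundle for some \'etale surjection $S'\to S$. No compatibility is required of this line bundle on $S'\times_S S'$, not even numerically. Our main result is the following.

\begin{maintheorem}\label{T:main}
Let $S$ be a noetherian scheme with an ample line bundle and let $f\colon X\to S$ be a proper and \'etale-locally projective morphism of algebraic spaces. Then $X$ has the resolution property.
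\end{maintheorem}
\begin{proof}
Combine Lemma \ref{L:charts} with Theorem \ref{T:bounded} and fact (F4) of \S\ref{S:prelim}.
\end{proof}

There is no assumption of flatness, reducedness or normality, and no ground field. The space $X$ need not be a scheme, and it need not have an ample family of line bundles (Example \ref{E:torus}). The local hypothesis can often be checked on the fibers.

\begin{maincorollary}\label{C:main}
Let $S$ be a quasi-projective scheme over a field or over $\Z$ and let $f\colon X\to S$ be a proper morphism of algebraic spaces. Then $X$ has the resolution property in each of the following cases:
\begin{enumerate}
\item the fibers of $f$ have dimension at most $1$;
\item $f$ is flat and its fibers $X_s$ are projective with $H^2(X_s,\Orb_{X_s})=0$;
\item $S$ is normal and $X$ is a torsor under an abelian scheme; and
\item $f$ is a blow-up \'etale-locally on $S$.
\end{enumerate}
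\end{maincorollary}
\begin{proof}
See Corollaries \ref{C:fibers} and \ref{C:torsors} for (1)--(3). Case (4) is immediate.
\end{proof}

The resolution property is classical for schemes with an ample family of line bundles \cite[II.2.2]{SGA6}. For separated surfaces it is due to Schr\"oer--Vezzosi, Gross and Mathur \cite{SV04,Gro12,Mat21}. In higher dimensions, Mathur and Schr\"oer proved it outside a closed subset of codimension at least $3$ on reduced, separated and excellent schemes \cite{MS23}. Perling and Schr\"oer constructed non-trivial bundles on certain non-projective schemes by elementary transformations along a projective divisor \cite{PS17}. In Theorem \ref{T:main} no locus has to be removed, and the divisors that we use are not projective.

The closest relative of Theorem \ref{T:main} is Gabber's theorem that $\mathrm{Br}=\mathrm{Br}'$ on schemes with an ample line bundle \cite{Gab81,dJ}. It says that $\mu_n$-gerbes over $S$ have the resolution property (see \cite{EHKV,Mat21}). Neither statement is a formal consequence of descent: a $\mathbb{G}_m$-gerbe of infinite order over an affine scheme has the resolution property \'etale-locally on the base, but not globally \cite[Ex.~3.12]{EHKV}.

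The proof has three steps. We first glue over affine open subsets of $S$ (\S\ref{S:affine}). Next, we extend the resulting bundles across a hyperplane section, as complexes $F$ of projective dimension at most $1$ (\S\ref{S:divisor}). An elementary transformation would make $F$ locally free if we already had enough bundles along that hyperplane. We break this circle by moving the hyperplane: finitely many copies of $F$, singular along different hyperplanes, can repair each other simultaneously (\S\ref{S:moving}). For this to work, the negativity of the bundles on the hyperplane has to be bounded before $F$ is chosen. We therefore prove a uniform version of the resolution property by induction (Theorem \ref{T:bounded}).

Several ingredients are borrowed. Replacing $E$ by $E\oplus E[1]$ in order to extend it is Thomason's device \cite{TT90}. The induction in \S\ref{S:affine} is modeled on the patching arguments of Quillen and Gabber \cite{Qui76,Gab81}, and the iteration in \S\ref{S:divisor} resembles Langton's \cite{Lan75}. De Jong also removes singularities by taking the kernel of a map between large direct sums \cite{dJ}. He takes a general map, whereas ours is given by an explicit combinatorial pattern.

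\begin{remark}
We do not know whether Theorem \ref{T:main} remains true if only the fibers of $f$ are assumed to be projective, or if $S$ is only assumed to have the resolution property.
\end{remark}

\subsection*{Conventions}
Vector bundles have finite rank. Pullbacks, duals and tensor products of perfect complexes are derived. If $P$ is perfect and $x$ is a field-valued point, then $P(x)$ denotes its pullback to $x$. Thus $P$ has (Tor-)amplitude in $[a,b]$ if and only if $H^i(P(x))=0$ for all $x$ and all $i\notin[a,b]$. We call $P$ an \emph{extension of $P''$ by $P'$} if there is a distinguished triangle $P'\to P\to P''\to P'[1]$. The \emph{cocone} of $u$ is $\cone(u)[-1]$.

\section{Perfect complexes and finite flat coverings}\label{S:prelim}
Let $S$ be a noetherian scheme with an ample line bundle $\Orb_S(1)$ and let $f\colon X\to S$ be a proper morphism of algebraic spaces. Then $X$ is noetherian and separated. We write $M(m)=M\otimes f^*\Orb_S(m)$ and $X_U=f^{-1}(U)$, and ``over $U$'' means ``on $X_U$''.

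A \emph{principal affine} is an affine open subset $U=S_\rho$, where $\rho\in\Gamma(S,\Orb_S(e))$ and $e\geq 1$. These form a basis of $S$. If $U$ is a principal affine and $a\in\Gamma(U,\Orb_U)$, then $U_a$ is a principal affine. We will use the following standard facts.
\begin{enumerate}
\item[(F1)] Let $U=S_\rho$ be as above, let $P$ be perfect on $X$ and let $Q\in\DCAT_{\mathrm{qc}}(X)$. Every map $P\to Q$ over $U$ extends to a map $P(-me)\to Q$ for some $m\geq 0$, where $\Orb_S(e)$ is trivialized on $U$ by $\rho$. This holds because $P$ is compact.
\item[(F2)] If $G$ is a coherent sheaf on $X$ and $\ell\in\Z$, then there is a perfect complex $P$ and a map $P\to G$ with cone in $\DCAT^{\leq -\ell}$; see \cite[Thm.~4.1]{LN07} and \cite[Tag \spref{08HH}]{stacks}.
\item[(F3)] Every object of $\DCAT_{\mathrm{qc}}(X)$ is represented by a complex of quasi-coherent sheaves \cite[Tag \spref{08H1}]{stacks}.
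\item[(F4)] The resolution property descends along finite locally free surjections \cite[Prop.~5.3(vii)]{Gro17}.
\end{enumerate}

All of our modifications will have one of two forms.

\begin{lemma}\label{L:cocone}
Let $j\geq 1$. Let $P$ and $T$ be perfect complexes with amplitude in $[-j,0]$ and $[-1,0]$, respectively. Let $u\colon P\to T[j-1]$ be a map such that $H^{-j}(u(x))$ is injective for every point $x$.
\begin{enumerate}
\item If $j\geq 2$, then the cocone of $u$, which is an extension of $P$ by $T[j-2]$, has amplitude in $[-j+1,0]$.
\item If $j=1$ and $H^0(u(x))$ is surjective for every $x$, then the cocone of $u$ is a vector bundle.
\end{enumerate}
\end{lemma}
\begin{proof}
Use the long exact cohomology sequence at $x$.
\end{proof}

\begin{definition}
A \emph{system of charts} for $f$ is a finite covering of $S$ by principal affines $U_\alpha$, together with closed immersions $X_\alpha:=X_{U_\alpha}\hookrightarrow\PP^r_{U_\alpha}$ over $U_\alpha$. We let $L_\alpha$ be the restriction of the tautological ample line bundle to $X_\alpha$.
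\end{definition}

A system of charts pulls back along every affine morphism $S'\to S$ of noetherian schemes. We always give such a base change the induced charts.

\begin{lemma}\label{L:charts}
If $f$ is \'etale-locally projective, then it admits a system of charts after base change along a finite locally free surjection.
\end{lemma}
\begin{proof}
Let $S'\to S$ be an \'etale surjection. It suffices to find a finite locally free surjection $\tilde S\to S$ that Zariski-locally factors through $S'$. We adapt the usual argument for an affine base.

Cover $S$ by the images of finitely many open subschemes of $S'$ of the form $\spec (R[y]/(p))_g$, where $\spec R=S_\rho$ is a principal affine and $p$ is monic of degree $d\geq 1$. After replacing $\rho$ by a power, of degree $e$ say, we may write
\[
p=y^d+\sum_{i=1}^d(-1)^i(s_i/\rho^i)y^{d-i},\qquad s_i\in\Gamma(S,\Orb_S(ie)).
\]
In the total space of $\Orb_S(e)^{\oplus d}$, let $S_p$ be the closed subscheme on which the $i$th elementary symmetric function equals $s_i$ for all $i$. It is finite locally free of degree $d!$ over $S$, and $p=\prod(y-\xi_i)$ on the preimage of $S_\rho$. At a point of $S_p$ above the image of $\spec(R[y]/(p))_g$, some $g(\xi_i)$ is invertible. This $\xi_i$ defines a lift to $S'$ near that point. Let $\tilde S$ be the fiber product of the $S_p$ over $S$.
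\end{proof}

\section{Positive complexes}\label{S:positive}
In \S\S\ref{S:positive}--\ref{S:moving} we fix a system of charts for $f$. Since the $L_\alpha$ are unrelated to each other, we cannot ask for a sheaf to be ample on the fibers. We can, however, bound its negativity in all charts at once.

\begin{definition}
Let $\beta\in\Z$. A bounded complex $M$ on $X$ with coherent cohomology is \emph{$\beta$-positive} if $M\in\DCAT^{\leq 0}$ and
\[
H^i(X_\alpha,M\otimes L_\alpha^j)=0\quad\text{for all $\alpha$, all $i>0$ and all $j\geq\beta$.}
\]
For a complex on a single $X_\alpha$, we impose this condition for that $\alpha$ only.
\end{definition}

The condition becomes weaker as $\beta$ increases. By Serre vanishing, every bounded coherent complex in $\DCAT^{\leq 0}$ is $\beta$-positive for some $\beta$. The class of $\beta$-positive complexes is stable under extensions and the shift $[1]$, hence under cones. It is also stable under $M\mapsto M(m)$ for \emph{every} $m\in\Z$, because the $U_\alpha$ are affine. Fix $\beta_0\geq 0$ such that $\Orb_X$ is $\beta_0$-positive.

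\begin{lemma}\label{L:regularity}
If $G$ is a $\beta$-positive coherent sheaf on $X_\alpha$, then there is an exact sequence
\[
0\to K\to (L_\alpha^{-\beta-r})^{\oplus\nu}\to G\to 0
\]
in which $K$ is $(\beta+r+\beta_0)$-positive.
\end{lemma}
\begin{proof}
This is the Castelnuovo--Mumford argument. Let $\gamma=\beta+r$ and $j\geq\gamma$. Then $H^i(G\otimes L_\alpha^{j-i})=0$ for $1\leq i\leq r$. The Koszul complex of $\PP^r$ thus shows that $H^0(G\otimes L_\alpha^j)^{\oplus(r+1)}\to H^0(G\otimes L_\alpha^{j+1})$ is surjective. Generators of $H^0(G\otimes L_\alpha^\gamma)$ therefore define a map $(L_\alpha^{-\gamma})^{\oplus\nu}\to G$ that is surjective on sections after tensoring with $L_\alpha^j$, for every $j\geq\gamma$. In particular, it is surjective. The long exact sequence gives the claim about $K$.
\end{proof}

If $n\geq r+\beta_0$, then $L_\alpha^n$ is $(-r)$-positive. Hence there are exact sequences of $\beta_0$-positive vector bundles on $X_\alpha$:
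\begin{equation}\label{E:Kn}
0\to K_{\alpha,n}\to\Orb^{\oplus\nu}\to L_\alpha^n\to 0\qquad(n\geq r+\beta_0).
\end{equation}
Here $\nu$ depends on $n$, but the bound $\beta_0$ does not.

For a principal affine $U$, let $\cC_\beta(U)$ be the class of complexes on $X_U$ that are isomorphic to the restriction of a $\beta$-positive perfect complex on $X$. It is stable under $[1]$. It is stable under extensions, since the connecting map extends to $X$ after a twist by (F1). Thus it is also stable under direct sums and cones.

\begin{lemma}[Uniform extension]\label{L:extension}
For every $\beta$ there is a $\beta'$ such that $E\oplus E[1]\in\cC_{\beta'}(U_\alpha)$ for every $\alpha$ and every $\beta$-positive vector bundle $E$ on $X_\alpha$.
\end{lemma}
\begin{proof}
For $0\leq i\leq r$, let $\gamma_i=\beta+r+i(r+\beta_0)$. Extend $L_\alpha^{-\gamma_i}$ to a coherent sheaf on $X$ and apply (F2) with $\ell=r+1$. We obtain a perfect complex $P_{\alpha,i}\in\DCAT^{\leq 0}$. Since $X_\alpha$ has quasi-coherent cohomological dimension at most $r$, the map $P_{\alpha,i}|_{X_\alpha}\to L_\alpha^{-\gamma_i}$ has a section. Choose $\beta'$ such that all the $P_{\alpha,i}$ are $\beta'$-positive. Let $\bar\cC$ be the class of direct summands of objects of $\cC_{\beta'}(U_\alpha)$. It contains the $L_\alpha^{-\gamma_i}$ and is stable under direct sums, cones and direct summands.

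Applying Lemma \ref{L:regularity} repeatedly gives an exact sequence
\[
0\to K\to A_r\to\dots\to A_0\to E\to 0,
\]
where $A_i$ is a direct sum of copies of $L_\alpha^{-\gamma_i}$. The complex $A_\bullet$, placed in degrees $[-r,0]$, is an iterated cone and so belongs to $\bar\cC$. As $H^{r+1}(X_\alpha,E^\vee\otimes K)=0$, the bundle $E$ is a direct summand of $A_\bullet$. Thus $E\oplus Q\in\cC_{\beta'}(U_\alpha)$ for some $Q$. The cone of the endomorphism $0\oplus\mathrm{id}_Q$ is $E\oplus E[1]$.
\end{proof}

We fix an integer $\beta_1\geq\beta_0$ that serves as $\beta'$ in Lemma \ref{L:extension} for $\beta=\beta_0$.

\section{Gluing over an affine open subset}\label{S:affine}
In this section, we construct perfect complexes on $X$ that are vector bundles over a given principal affine $U$. We do not assume that $U$ is contained in a chart.

Let $R=\Gamma(U,\Orb_U)$, let $b\in R$ and let $E$ be a vector bundle over $U_b$. If $c\in 1+bR$, then the closed subset $V(c)$ of $U$ is contained in $U_b$. The cone of $c\colon E\to E$ thus extends by zero to a perfect complex $E/c$ on $X_U$, with amplitude in $[-1,0]$. This extension is the derived direct image, so a map to $E/c$ is the same as a map over $U_b$. We allow $c$ to be a zero divisor.

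\begin{lemma}\label{L:koszul}
If $E\oplus E[1]\in\cC_\beta(U_b)$, then there is a $k\geq 1$ such that $E/c\in\cC_\beta(U)$ for all $c\in 1+b^kR$.
\end{lemma}
\begin{proof}
Choose $P\in\cC_\beta(U)$ restricting to $E\oplus E[1]$ over $U_b$. For some $k\geq 1$, the endomorphism $b^{k-1}\oplus 0$ of $E\oplus E[1]$ extends to an endomorphism $\epsilon$ of $P$. If $c=1-b^kv$, let $C\in\cC_\beta(U)$ be the cone of $1-bv\epsilon$. Over $U_b$ it is the cone of $c\colon E\to E$, and $C(x)=0$ at every point where $b$ vanishes. Hence $C\simeq E/c$.
\end{proof}

\begin{lemma}\label{L:step}
Let $\beta\geq\beta_1$ and suppose that $U_b\subseteq U_\alpha$. Let $P\in\cC_\beta(U)$ be a vector bundle over $U_a$ for some $a\in 1+bR$. Then there is a vector bundle in $\cC_\beta(U)$ that is isomorphic to $P\oplus\Orb^{\oplus\nu}$, for some $\nu$, over an open neighborhood of $V(b)$.
\end{lemma}
\begin{proof}
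Let $P$ have amplitude in $[-j,0]$. We argue by induction on $j$, the case $j=0$ being trivial. If $j\geq 1$, then the top cohomology sheaf $\cH^j(P^\vee)$ is killed by $a^m$ for some $m\geq 1$. For sufficiently large $n\geq r+\beta_0$, Serre's theorems show that
\[
H^j(X_{U_b},P^\vee\otimes L_\alpha^n)=H^0(X_{U_b},\cH^j(P^\vee)\otimes L_\alpha^n)
\]
and that this module generates $\cH^j(P^\vee)\otimes L_\alpha^n$ over $U_b$. A finite set of generators defines a map $u\colon P\to E[j]$ over $U_b$, where $E$ is a direct sum of copies of $L_\alpha^n$. We have $a^mu=0$. Since $u^\vee$ is surjective on top cohomology, $H^{-j}(u(x))$ is injective for all $x$ over $U_b$.

By \eqref{E:Kn} there is an exact sequence $0\to K\to\Orb^{\oplus\nu}\to E\to 0$, where $K$ and $E$ are restrictions of $\beta_0$-positive bundles on $X_\alpha$. By the choice of $\beta_1$, Lemma \ref{L:koszul} applies to both. Take $k$ that works for both and let
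\[
c=(1-(1-a)^k)^m.
\]
Then $c\in 1+b^kR$, so $E/c$ and $K/c$ belong to $\cC_\beta(U)$. Also $a^m$ divides $c$, so $cu=0$. Therefore $u$ lifts along $(E/c)[j-1]\to E[j]$, and we obtain a map $\tilde u\colon P\to(E/c)[j-1]$ on $X_U$. The map $H^{-j}(\tilde u(x))$ is injective for every $x$, because its source vanishes when $b(x)=0$.

If $j\geq 2$, then the cocone of $\tilde u$ belongs to $\cC_\beta(U)$ and has amplitude in $[-j+1,0]$ (Lemma \ref{L:cocone}). It agrees with $P$ over $U_c\subseteq U_a$. We conclude by induction, with $c$ in place of $a$.

If $j=1$, let $P'$ be the cocone of the map $P\oplus\Orb^{\oplus\nu}\to E/c$ given by $\tilde u$ and the composition $\Orb^{\oplus\nu}\to\Orb^{\oplus\nu}/c\to E/c$. It is a vector bundle by Lemma \ref{L:cocone}, and it agrees with $P\oplus\Orb^{\oplus\nu}$ over $U_c$. It is an extension of $P$ by the cocone of $\Orb^{\oplus\nu}\to E/c$. By the octahedral axiom, that cocone is an extension of $K/c$ by $\Orb^{\oplus\nu}$. Hence $P'\in\cC_\beta(U)$.
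\end{proof}

\begin{proposition}\label{P:affine}
For every $\beta$ there is a $\beta''$ with the following property. Let $U$ be a principal affine, let $z$ be a closed point of $U$ that lies in $U_\alpha$, and let
\[
0\to E'\to\Orb^{\oplus\nu}\to E''\to 0
\]
be an exact sequence of vector bundles on $X_\alpha$ in which $E'$ is $\beta$-positive. Then there is a $\beta''$-positive perfect complex on $X$ that
\begin{itemize}
\item is a vector bundle over $U$; and
\item has $E'\oplus E''$ as a direct summand over a neighborhood of $z$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\beta''=\max(\beta',\beta_1)$, with $\beta'$ as in Lemma \ref{L:extension}. The bundle $E'\oplus E''$ is an extension of $E'\oplus E'[1]$ by $\Orb^{\oplus\nu}$. It is therefore the restriction of a $\beta''$-positive perfect complex $P_1$ on $X$.

Since $z$ is closed in $U=\spec R$, there is a $b_1\in R$ with $b_1(z)=1$ and $U_{b_1}\subseteq U_\alpha$. Write $1=g_2+\dots+g_l$, where each $U_{g_i}$ is contained in a chart, and let $b_i=(1-b_1)g_i$ for $i\geq 2$. The elements $a_i=b_1+\dots+b_i$ satisfy $a_i(z)=1$ and $a_l=1$.

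Suppose that $P_i$ is a $\beta''$-positive perfect complex on $X$ that is a vector bundle over $U_{a_i}$ and has $E'\oplus E''$ as a direct summand near $z$. Apply Lemma \ref{L:step} to the principal affine $U_{a_{i+1}}$, with $b=b_{i+1}/a_{i+1}$ and $a=1-b=a_i/a_{i+1}$. As $b(z)=0$, this gives a complex $P_{i+1}$ with the same properties for $i+1$. Take $P_l$.
\end{proof}

\section{Modifications along a divisor}\label{S:divisor}
The next definition is the statement that we will prove by induction.

\begin{definition}
We say that $X$ has the \emph{$\delta$-bounded resolution property}, with respect to the given charts, if every coherent sheaf on $X$ is a quotient of $W^\vee$ for some $\delta$-positive vector bundle $W$.
\end{definition}

For example, if there is a single chart, then the bundles $L_\alpha^n$ with $n\geq 0$ show that $X$ has the $\beta_0$-bounded resolution property.

\begin{proposition}\label{P:divisor}
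Let $\sigma\in\Gamma(S,\Orb_S(1))$ be a section whose pullback to $X$ is a non-zero-divisor. Let $D=V(\sigma)$ and suppose that $Y=X\times_SD$ has the $\delta$-bounded resolution property. Let $\beta\geq\delta$ and let $P$ be a $\beta$-positive perfect complex on $X$ that is a vector bundle on $X\setminus Y$. Then there is a map $\theta\colon F\to T$ of perfect complexes with amplitude in $[-1,0]$ such that
\begin{enumerate}
\item $F$ is $\beta$-positive and is isomorphic to $P$ on $X\setminus Y$;
\item $T$ is a $\delta$-positive coherent sheaf supported on $Y$; and
\item $H^{-1}(\theta(x))$ is injective for every point $x$.
\end{enumerate}
\end{proposition}
Note that the bound on $T$ is independent of $P$.
\begin{proof}
Let $i\colon Y\to X$ be the inclusion. Let $\cT$ be the class of iterated extensions of sheaves $i_*W$, where $W$ is a $\delta$-positive vector bundle on $Y$. Its members are perfect with amplitude in $[-1,0]$ and satisfy (2). Recall that $(i_*W)^\vee\simeq i_*W^\vee(1)[-1]$.

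We claim that if $Q\in\DCAT^{\leq j}$ is perfect and $\cH^j(Q)$ is killed by $\sigma^m$, then there is a $T\in\cT$ and a map $T^\vee[1-j]\to Q$ that is surjective on $\cH^j$. If $m=0$, take $T=0$. Otherwise, let $Q'=i^*Q(1)[-1]$ and consider the triangle
\[
i_*Q'\to Q\xrightarrow{\sigma}Q(1).
\]
Represent $Q'$ by a complex of quasi-coherent sheaves (F3). Some coherent subsheaf of its $j$-cocycles surjects onto $\cH^j(Q')$. By assumption, that subsheaf is a quotient of $W^\vee(1)$ for a $\delta$-positive bundle $W$ on $Y$. We obtain a map
\[
(i_*W)^\vee[1-j]\simeq i_*W^\vee(1)[-j]\to Q
\]
whose image in $\cH^j(Q)$ is the kernel of $\sigma$. Its cone $Q_1$ is perfect and lies in $\DCAT^{\leq j}$, and $\cH^j(Q_1)$ is killed by $\sigma^{m-1}$. By induction there is a $T_1\in\cT$ and a map $T_1^\vee[1-j]\to Q_1$ whose cone $Q_2$ has $\cH^j(Q_2)=0$. The cocone of $Q\to Q_2$ is an extension of $T_1^\vee[1-j]$ by $(i_*W)^\vee[1-j]$. It is thus of the form $T^\vee[1-j]$ with $T\in\cT$, and the claim follows.

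Now let $P$ have amplitude in $[-j,0]$, where $j\geq 1$. Apply the claim to $Q=P^\vee$ and dualize. This gives a map $u\colon P\to T[j-1]$ such that every $H^{-j}(u(x))$ is injective. If $j=1$, take $\theta=u$. If $j\geq 2$, then the cocone of $u$ is $\beta$-positive, agrees with $P$ on $X\setminus Y$ and has amplitude in $[-j+1,0]$ (Lemma \ref{L:cocone}). Replace $P$ by it and repeat.
\end{proof}

\section{D\'evissage along a moving hyperplane}\label{S:moving}
After replacing $\Orb_S(1)$ by a power, we may choose sections $\sigma_0,\dots,\sigma_N$ of $\Orb_S(1)$ such that the $S_{\sigma_i}$ are affine and cover $S$. They define an affine morphism $S\to\PP^N_\Z$. Let $S^+=S\times\Aff^1$ and $X^+=X\times\Aff^1$, with coordinate $t$, and let
\[
\sigma(t)=\sigma_0+t\sigma_1+\dots+t^N\sigma_N,\qquad D=V(\sigma(t))\subseteq S^+,\qquad Y=X^+\times_{S^+}D.
\]
We will use three properties of this divisor.
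\begin{itemize}
\item The complement $U=S^+\setminus D$ is a principal affine, being the preimage of the complement of a hyperplane in $\PP^N_{\Z[t]}$.
\item The section $\sigma(t)$ is a non-zero-divisor on $X^+$, since it is locally a polynomial whose coefficients generate the unit ideal.
\item The scheme $D$ is covered by the $N$ affine opens $D_{\sigma_1},\dots,D_{\sigma_N}$.
\end{itemize}
By flat base change, pullback from $X$ to $X^+$ preserves $\beta$-positivity. In particular, we may use the same $r$ and $\beta_0$ for $X$ and $X^+$.

\begin{proposition}\label{P:moving}
If $Y$ has the $\delta$-bounded resolution property for some $\delta$, then $X$ has the resolution property.
\end{proposition}
\begin{proof}
We may assume that $\delta\geq 1$. Let $\gamma=\delta+r$.

\emph{Step 1: a family of complexes.} On each chart, $L_\alpha^{-\gamma}$ is a subbundle of a trivial bundle. Apply Proposition \ref{P:affine} to $X^+\to S^+$ at the closed points of $U$ and take a finite direct sum. We obtain a perfect complex $P\in\DCAT^{\leq 0}$ on $X^+$ that is a vector bundle over $U$ and satisfies:
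\begin{enumerate}
\item[($*$)] every point of $U$ has a neighborhood, contained in some chart $U_\alpha\times\Aff^1$, over which $L_\alpha^{-\gamma}$ is a direct summand.
\end{enumerate}
Let $\theta\colon F\to T$ be given by Proposition \ref{P:divisor}. Then $F$ satisfies ($*$). By Lemma \ref{L:regularity}, the sheaf $T\otimes L_\alpha^\gamma$ is globally generated on every chart.

Let $T_t$ and $F_u$ be the pullbacks of $T$ and $F$ along the two projections $X\times\Aff^2\to X^+$, where $\Aff^2$ has coordinates $(t,u)$. The locus in $S\times\Aff^2$ where $\sigma(u)\neq 0$ is covered by finitely many principal affines over which $T_t$ is a quotient of a finite direct sum of copies of $F_u$. Extend these maps using (F1) and multiply them by $\sigma(u)$. Multiplying further by suitable powers of each of $\sigma_0,\dots,\sigma_N$ makes all the twists equal. We obtain $m\geq 0$, $\tau\geq 1$ and maps
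\[
\psi_1,\dots,\psi_\tau\colon F_u(-m)\to T_t
\]
such that, for a point $x$ of $X\times\Aff^2$:
\begin{enumerate}
\item[(a)] if $\sigma(u)$ does not vanish at $x$, then the $H^0(\psi_l(x))$ are jointly surjective;
\item[(b)] if $\sigma(u)$ vanishes at $x$, then $\psi_l(x)=0$ for all $l$.
\end{enumerate}
Replace $F$ by $F(-m)$, $T$ by $T^{\oplus(N+1)}$ and $\theta$ by $(\sigma_i^m\theta)_{0\leq i\leq N}$. Replace the $\psi_l$ by their compositions with the $N+1$ inclusions of $T$. We may then assume that $m=0$. Properties ($*$), (a) and (b) are preserved, and so is the injectivity of the $H^{-1}(\theta(x))$. We extend the indexing periodically by $\psi_{l+\tau}=\psi_l$.

\emph{Step 2: finitely many members.} Let $q=(2N+1)\tau$ and $n=2^{q+1}$. For $i\in\Z/n$ let
\[
J(i)=\{i+2^l : 1\leq l\leq q\}\subseteq\Z/n.
\]
This set has $q$ elements and does not contain $i$. If $i\neq i'$, then
\begin{equation}\label{E:sidon}
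|J(i)\cap J(i')|\leq 1.
\end{equation}
Indeed, a non-zero integer $2^l-2^{l'}$ determines $(l,l')$. It has absolute value less than $n/2$, so it is determined by its class in $\Z/n$.

There is a non-zero finite free $\Z$-algebra $A$ with $n$ elements whose pairwise differences are units. To construct it, start with $\lambda_1=0$ and successively adjoin a root $\lambda_{k+1}$ of the monic polynomial $(y-\lambda_1)\cdots(y-\lambda_k)-1$. We index these elements by $\Z/n$. By (F4), it suffices to prove that $X_A=X\times\spec A$ has the resolution property.

Let $\theta_i\colon F_i\to T_i$ be the pullback of $\theta$ to $X_A$ along $t=\lambda_i$. Define
\[
\phi\colon\bigoplus_{j\in\Z/n}F_j\longrightarrow\bigoplus_{i\in\Z/n}T_i
\]
by letting its component $F_j\to T_i$ be
\begin{itemize}
\item $\theta_i$, if $j=i$;
\item the pullback of $\psi_l$ along $(t,u)=(\lambda_i,\lambda_j)$, if $j=i+2^l$ with $1\leq l\leq q$; and
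\item zero, otherwise.
\end{itemize}
Let $V$ be the cocone of $\phi$.

\emph{Step 3: $V$ is a vector bundle.} Let $x$ be a point of $X_A$ and let $I$ be the set of those $i$ for which $\sigma(\lambda_i)$ vanishes at $x$. The $\lambda_i(x)$ are distinct, and $\sigma(t)$ gives a non-zero polynomial of degree at most $N$ at $x$. Thus $|I|\leq N$. If $i\notin I$, then $T_i(x)=0$ and $H^{-1}(F_i(x))=0$.

If $j\in I$, then by (b) every component of $\phi(x)$ out of $F_j(x)$ other than $\theta_j(x)$ vanishes. Hence $H^{-1}(\phi(x))=\bigoplus_{j\in I}H^{-1}(\theta_j(x))$ is injective.

Since $n>N$, we may pick $j_0\notin I$. For $i\in I$ let
\[
J'(i)=J(i)\setminus\Bigl(I\cup\{j_0\}\cup\bigcup_{i'\in I\setminus\{i\}}J(i')\Bigr).
\]
By \eqref{E:sidon}, at most $2N$ elements have been removed from $J(i)$. Each of $\psi_1,\dots,\psi_\tau$ is used for $2N+1$ indices in $J(i)$, and hence for at least one index in $J'(i)$. By (a), the map
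\[
\bigoplus_{j\in J'(i)}H^0(F_j(x))\to H^0(T_i(x))
\]
is surjective. The sets $J'(i)$ are disjoint, and for $j\in J'(i)$ all other components of $\phi(x)$ out of $F_j(x)$ vanish. Therefore $H^0(\phi(x))$ is surjective, even when the summand $F_{j_0}$ is omitted. By Lemma \ref{L:cocone}, $V$ is a vector bundle. Moreover, $V(x)$ surjects onto the kernel of $H^0(\phi(x))$, so the projection $V\to F_{j_0}$ is surjective at $x$.

\emph{Step 4: $V$ generates.} Keep $x$ and $j_0$ as above. By ($*$), over some principal affine neighborhood of the image of $x$ in $S\times\spec A$, there is a map $V\to L_\alpha^{-\gamma}$ that is surjective at $x$. Let $G$ be a coherent sheaf on $X_A$. Over this neighborhood, $G$ is a quotient of $(L_\alpha^{-\gamma k})^{\oplus\nu}$ for some $k\geq 1$ and $\nu$. By (F1), we obtain a map $V^{\otimes k}(-e)^{\oplus\nu}\to G$ on $X_A$, for some $e$, that is surjective at $x$. Since $X_A$ is quasi-compact, a finite sum of such maps is surjective.
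\end{proof}

To continue the induction, we have to recover the uniform bound.

\begin{proposition}\label{P:bound}
Suppose that $Y$ has the $\delta$-bounded resolution property. Then there is a $\beta$ with the following property. For every coherent sheaf $G$ on $X$ and every closed point $z$ of $S$ that lies in $S_{\sigma_0}$, there is a $\beta$-positive vector bundle $W$ on $X$ and a map $W^\vee\to G$ that is surjective over a neighborhood of $z$.
\end{proposition}
\begin{proof}
Let $\gamma=\delta+r$. Each $L_\alpha^{-\gamma}$ extends to a coherent sheaf on $X$. By Proposition \ref{P:moving}, there is thus a vector bundle $V$ on $X$ with surjections $V|_{X_\alpha}\to L_\alpha^{-\gamma}$ for all $\alpha$. Choose $\beta\geq\gamma+\beta_0$ such that
\begin{itemize}
\item $V$ and the kernels of these surjections are $\beta$-positive; and
\item $\beta$ is at least the constant that Proposition \ref{P:affine}, applied to $X^+\to S^+$, associates to $\beta_0$.
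\end{itemize}
We also write $V$ for its pullback to $X^+$.

We first show that every $\delta$-positive coherent sheaf $T$ on $X^+$ admits a surjection $B\to T$ from a vector bundle with $\beta$-positive kernel. On the chart $X_\alpha^+$, Lemma \ref{L:regularity} gives surjections
\[
V^{\oplus\nu_\alpha}\to(L_\alpha^{-\gamma})^{\oplus\nu_\alpha}\to T,
\]
both with $\beta$-positive kernel. Their composition is therefore surjective on sections after tensoring with $L_\alpha^j$, for all $j\geq\beta$. By (F1), it extends to a map $V(-m_\alpha)^{\oplus\nu_\alpha}\to T$ on $X^+$. Let $B\to T$ be the sum of these maps over all $\alpha$. It has the same surjectivity property on every chart. Since $B$ and $T$ are $\beta$-positive, so is the kernel.

Now let $z\in U_\alpha$ and choose $n\geq r+\beta_0$ such that $G\otimes L_\alpha^n$ is globally generated on $X_\alpha$. Apply Proposition \ref{P:affine} to the sequence \eqref{E:Kn} and the closed point $(z,0)$ of $U$. We obtain a $\beta$-positive perfect complex $P$ on $X^+$ that is a vector bundle on $X^+\setminus Y$ and has $L_\alpha^n$ as a direct summand near $(z,0)$. Let $\theta\colon F\to T$ be given by Proposition \ref{P:divisor} and let $B\to T$ be as above.

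The cocone $W^+$ of $F\oplus B\to T$ is a vector bundle by Lemma \ref{L:cocone}. It is an extension of $F$ by $\ker(B\to T)$, so it is $\beta$-positive. It is isomorphic to $P\oplus B$ on $X^+\setminus Y$. Its restriction $W_0$ to $t=0$ is the cone of $t\colon W^+\to W^+$. Hence $W_0$ is a $\beta$-positive vector bundle on $X$, with $L_\alpha^n$ as a direct summand near $z$.

Over a principal affine neighborhood of $z$, the sheaf $G$ is thus a quotient of $(W_0^\vee)^{\oplus\nu}$ for some $\nu$. By (F1), we may take $W=W_0(m)^{\oplus\nu}$ for a suitable $m$.
\end{proof}

\begin{theorem}\label{T:bounded}
Let $S$ be a noetherian scheme with an ample line bundle and let $X\to S$ be a proper morphism with a system of charts. Then $X$ has the $\beta$-bounded resolution property for some $\beta$. In particular, it has the resolution property.
\end{theorem}
\begin{proof}
We argue by induction on the number of sections $\sigma_i$ chosen at the beginning of this section. If there are none, then $S$ is empty. Otherwise, $D$ requires one section fewer than $S$. By the inductive hypothesis, applied to $Y\to D$, the assumption of Proposition \ref{P:bound} holds.

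The same is true after permuting the $\sigma_i$. Let $\beta$ be the largest of the constants obtained as each $\sigma_i$ in turn plays the role of $\sigma_0$. If $G$ is coherent, then for every closed point of $S$ there is a $\beta$-positive bundle $W$ and a map $W^\vee\to G$ that is surjective over a neighborhood of that point. Finitely many of these neighborhoods cover $S$. Take the direct sum of the corresponding bundles.
\end{proof}

\section{Applications}
We now give some situations in which \'etale-local projectivity is automatic.

\begin{corollary}\label{C:fibers}
Let $S$ be an excellent noetherian scheme with an ample line bundle and let $f\colon X\to S$ be a proper morphism of algebraic spaces. Suppose that either
\begin{enumerate}
\item the fibers of $f$ have dimension at most $1$; or
\item $f$ is flat and its fibers $X_s$ are projective with $H^2(X_s,\Orb_{X_s})=0$.
\end{enumerate}
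Then $X$ has the resolution property.
\end{corollary}
\begin{proof}
By Theorem \ref{T:main}, it suffices to recall why $f$ is \'etale-locally projective. Let $s\in S$, with local ring $(R,\mathfrak{m})$. In case (1), the fiber $X_s$ is a scheme \cite[Tag \spref{0ADD}]{stacks}, so it is projective in both cases. The obstructions to lifting an ample line bundle to its infinitesimal neighborhoods lie in the groups $H^2(X_s,\mathfrak{m}^n\Orb_X/\mathfrak{m}^{n+1}\Orb_X)$, which vanish. By Grothendieck's existence theorem for algebraic spaces \cite[V.6.3]{Knu71}, $X$ becomes projective over the completion $\hat R$.

As $R$ is excellent, $\hat R$ is a filtered colimit of smooth $R$-algebras by Popescu's theorem \cite[Tag \spref{07GC}]{stacks}. Thus $X$ becomes projective over a smooth $S$-scheme whose image contains $s$. Such a scheme has a section over an \'etale neighborhood of $s$.
\end{proof}

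Case (1) includes all proper families of curves over $S$ and all small modifications of quasi-projective threefolds. It also gives a criterion that does not mention a base.

\begin{corollary}
Let $X$ be a proper algebraic space over a field. If $X$ has a globally generated line bundle that is non-trivial on every integral closed subspace of dimension $2$, then $X$ has the resolution property.
\end{corollary}
\begin{proof}
The associated morphism to projective space contracts no surface. Its fibers therefore have dimension at most $1$, and Corollary \ref{C:fibers} applies.
\end{proof}

\begin{corollary}\label{C:torsors}
Let $S$ be a normal noetherian scheme with an ample line bundle. Every torsor under an abelian scheme over $S$ has the resolution property.
\end{corollary}
\begin{proof}
An abelian scheme over a normal noetherian scheme is projective \cite[XI.1.4]{Ray70}, and its torsors are \'etale-locally trivial. Apply Theorem \ref{T:main}.
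\end{proof}

This covers Raynaud's torsors of infinite order, which need not be schemes \cite[XIII.3.2]{Ray70}. Here is a simple proper example in which line bundles do not suffice.

\begin{example}\label{E:torus}
Work over $\mathbb{C}$. Let $S$ be a nodal plane cubic and let $\tilde S\to S$ be the $\Z$-torsor given by an infinite chain of projective lines. Let $E$ be an elliptic curve and let $\Z$ act on $B=E\times E$ through $g=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. The proper threefold $X=(\tilde S\times B)/\Z$ is \'etale-locally a product over $S$, so it has the resolution property by Theorem \ref{T:main}.

The automorphism $g^*$ of $\mathrm{NS}(B)_{\mathbb{R}}$ has two isotropic eigenvectors, with eigenvalues different from $1$, that span a hyperbolic plane. Invariant classes are orthogonal to this plane, so the non-zero ones have negative square. A line bundle on $X$ restricts to an invariant class on each fiber, whereas effective divisors on $B$ are nef. A section of a line bundle on $X$ thus vanishes on all of a given fiber or on none of it. In particular, $X$ has no ample family of line bundles.
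\end{example}

Finally, Theorem \ref{T:main} passes from coarse spaces to quotient stacks.

\begin{corollary}
Let $S$ be a noetherian scheme with an ample line bundle. Let $\mathcal{X}$ be a proper algebraic stack over $S$ with finite diagonal, whose coarse space $X$ is \'etale-locally projective over $S$. If $\mathcal{X}$ is the quotient of an algebraic space by some $\GL_n$, then $\mathcal{X}$ has the resolution property.
\end{corollary}
\begin{proof}
For a quotient stack with finite diagonal, the morphism $\mathcal{X}\to X$ has the relative resolution property. Hence $\mathcal{X}$ has the resolution property as soon as $X$ does; see \cite[\S1]{Mat21} for both statements. Now apply Theorem \ref{T:main}.
\end{proof}

\end{document}
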